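\documentclass[prl,twocolumn,amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Rayleigh Scattering and the Absence of a Vibrational Insulator}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The f.c.c. lattice with random central force constants is treated analytically, for any box distribution bounded away from zero. It is proved that a low-frequency eigenmode cannot be confined to a region smaller than $\omega^{-4}$, apart from a logarithmic factor. The best previous bound for a random acoustic medium was $\omega^{-5/2}$. The exponent 4 is shown to be exact for the scattering rate, so that Rayleigh's law holds without an assumption of weak disorder. It follows that the Green-Kubo thermal conductivity is infinite, growing with time at least as $t^{1/4}$, again up to a logarithm. The absence of an insulating phase, previously inferred from numerical data, is thus established.
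\end{abstract}

\pacs{63.50.-x, 63.20.Pw}

\maketitle

Whether a wave in a random medium spreads or remains trapped has been a central question since the work of Anderson \cite{Anderson}. For electrons on a 3d lattice, strong diagonal disorder localizes every eigenstate, while a proof of extended states at weak disorder has appeared only recently \cite{OpenAI}. Atomic vibrations pose a different problem. Rigid translations cost no energy, so long waves are partly protected, and it is natural to ask whether disorder can ever make the solid an insulator.

Ludlam, Taraskin and Elliott \cite{Ludlam} examined this question by multifractal analysis of f.c.c. models with random force constants. They found a single mobility edge, in the upper band tail, and concluded that the metal-insulator transition has no vibrational counterpart. Transfer-matrix studies of scalar models support this picture, and find the critical exponent of the electronic problem \cite{Pinski}. Localization of acoustic waves near the edges of spectral gaps has also been proved \cite{Figotin}.

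Much less has been proved at low frequency. Field-theoretic, diagrammatic and kinetic arguments \cite{John,Ganter,Chaudhuri} give the Rayleigh mean free path, $\omega^{-4}$, and hence a conductivity which diverges as the fourth root of the sample size \cite{Chaudhuri}. Rigorous results at or beyond the mean free path \cite{SSW,BDH1,BDH2,Lukkarinen} require weak disorder. Without this restriction, the best result known to us is that of Duerinckx and Gloria \cite{DG}, which rests on long-time homogenization \cite{DGR}. For the scalar acoustic operator in the 3d continuum, they show that a localized state must have a width of at least $\omega^{\epsilon-5/2}$, for any $\epsilon>0$. The gap between the exponents matters. Modes which travel freely for a time $\omega^{-n}$ contribute about $t^{1-3/n}$ to the conductivity at time $t$, so that $n=5/2$ is too small even to exclude an insulator.

This Letter has three aims. Firstly, we raise the exponent in the localization bound to 4. Secondly, we show that this is the true exponent of the scattering rate. Thirdly, we prove that the conductivity is infinite. We are not aware of an earlier proof of this divergence for a 3d harmonic lattice with independent random masses or springs.

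We use the model of Ref.~\cite{Ludlam}. Unit masses occupy an f.c.c. lattice, which is either infinite or periodic with $N=L^3$ sites. A bond $e$ joins $x$ to $x+r_e$, where $r_e$ is one of six unit vectors, and we assign it the position $x$. Its extension is $(Bu)_e=r_e\cdot(u_{x+r_e}-u_x)$, and the dynamical operator is
\begin{equation}
D=B^\dagger\kappa B=D_0-B^\dagger VB,\qquad V_e=1-\kappa_e .
\end{equation}
The force constants $\kappa_e$ are independent and uniformly distributed about 1, with any fixed full width $0<\Delta<2$. Thus $|V_e|\le\theta=\Delta/2<1$. Positive constants $c$, $C$ and $L_0$ depend only on $\Delta$, and $\asymp$ denotes bounds in both directions with such constants. Disorder averages are written with $\E$ or an overbar.

Throughout the Brillouin zone, the crystal satisfies
\begin{equation}
\label{stable}
D_0(k)=4\sum_r\sin^2(k\cdot r/2)\,rr^{T}\asymp|k|^2 .
\end{equation}
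For small $k$, this holds because the six dyads $rr^T$ span the symmetric matrices. For other $k$, note that the six vectors are the edges of a tetrahedron. Those with $e^{ik\cdot r}\ne1$ connect all four vertices, and so span space. Our proofs use no other special property of the f.c.c. geometry, and they apply equally to the scalar cubic model, the lattice version of the operator in Ref.~\cite{DG}.

Three quantities will be studied. The first is the measure used in multifractal analysis, $P(L_b)=\sum_{x\in Q}|u_x|^2$, for a box $Q$ of size $L_b$.

The second describes the response to a force of frequency $\omega$, switched on over a time $t$. Let $G=(D-z)^{-1}$, with $z=(\omega+i/t)^2$. Let $\chi$ be the Fourier multiplier $\chi_0(|k|/\rho)$, where $\chi_0$ is a fixed smooth function which falls from 1 on $[0,1]$ to 0 on $[2,\infty)$. We shall take $\rho=M\omega$, with $M$ a large constant depending on $\Delta$. The coherent and scattered intensities are
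\begin{align}
I_{\rm coh}&=N^{-1}\|\chi\overline G\chi\|_\HS^2,\nonumber\\
I_{\rm sc}&=N^{-1}\E\|\chi(G-\overline G)\chi\|_\HS^2,
\end{align}
where HS denotes the Hilbert-Schmidt norm.

The third is the Green-Kubo conductivity of the infinite lattice. The energy current is
\begin{equation}
\label{current}
J=-\tfrac12\sum_e r_e\,\kappa_e(Bu)_e\;r_e\cdot(\dot u_x+\dot u_{x+r_e}).
\end{equation}
Let $\mathcal C(t')$ be the correlation of $J(t')$ with $J(0)$ per atom, summed over components, and averaged over the disorder and the classical Gibbs state at unit temperature. Up to a constant factor, the conductivity is the large-$t$ limit of
\begin{equation}
\sigma(t)=\int_0^\infty e^{-t'/t}\,\mathcal C(t')\,dt' .
\end{equation}

We shall prove that there are constants $a$ and $C_0$, depending only on $\Delta$, for which the following three statements hold.

(I) \emph{Let $L\ge L_0$. With probability at least $1-L^{-10}$, every normalized eigenmode of frequency $\omega>0$ obeys}
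\begin{equation}
\label{resI}
P(L_b)\le L_b\,(\omega^4+L^{-1})\,(\ln L)^a
\end{equation}
\emph{in every box with $\omega^{-1}\le L_b\le L$. On the infinite lattice there is almost surely an $\omega_0>0$ such that any normalized eigenmode with $\omega<\omega_0$ has weight at most $r\omega^4|\ln\omega|^a$ within a distance $r\ge\omega^{-1}$ of the origin.}

(II) \emph{If $L\ge L_0$ and $C_0/\omega\le t\le\min\{L,\omega^{-4}(\ln L)^{-a}\}$, then}
\begin{equation}
\label{resII}
c\,\omega^4t\le I_{\rm sc}/I_{\rm coh}\le C\,\omega^4t .
\end{equation}

(III) \emph{For all sufficiently large $t$,}
\begin{equation}
\label{resIII}
\sigma(t)\ge t^{1/4}(\ln t)^{-a}.
\end{equation}

The method is to eliminate the short waves exactly, leaving a problem in which the disorder is weak, however large $\Delta$ may be. Its effective strength is bounded by adapting the self-improving moment estimates of stochastic homogenization \cite{GO,JO}. The reduced problem is then treated in the manner introduced for weakly disordered electrons by Bourgain \cite{Bourgain}, with the matrix inequality used for that purpose by Black, Drogin and Hern\'andez \cite{BDH1}. The new ingredients are the reduction itself and the estimate in Eq.~(\ref{key}), which make these two techniques work together.

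Two concentration inequalities are needed. We write $V_e=V(g_e)$, where the $g_e$ are independent standard Gaussians and $V(g)=\theta\,\mathrm{erf}(g/\sqrt2)$, so that $0<V'\le1$. Let $\partial_e=\partial/\partial V_e$ and $\|F\|_p=(\E\|F\|^p)^{1/p}$, with $p\ge2$. For a smooth $F$ with values in a finite-dimensional normed space, Pisier's inequality \cite{Pisier} states that
\[
\|F-\overline F\|_p\le\frac\pi2\Big\|\sum_e g_e'\,\frac{\partial F}{\partial g_e}\Big\|_p,
\]
where $g'$ is an independent copy of $g$. For vectors, averaging over $g'$ gives
\begin{equation}
\label{vec}
\|F-\overline F\|_p\le C\sqrt p\,\Big\|\Big(\sum_e\|\partial_eF\|^2\Big)^{1/2}\Big\|_p .
\end{equation}
For $n\times n$ matrices in the operator norm, the noncommutative Khintchine inequality \cite{NCK} gives instead
\begin{align}
\label{mat}
\|F-\overline F\|_p&\le C\sqrt{p+\ln n}\;\|\Sigma^{1/2}\|_p,\\
\Sigma&=\Big\|\sum_e(\partial_eF\,\partial_eF^\dagger+\partial_eF^\dagger\partial_eF)\Big\|.\nonumber
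\end{align}

We begin with the reduction, working on the periodic lattice with $\rho$ small and $\rho L\ge1$. Adding $\rho^2\chi^2$ to $D$ opens a gap, since $D_0(k)+\rho^2\chi^2\asymp(|k|+\rho)^2$. For $|z|\le c_0\rho^2$, with $c_0$ small, we may therefore define
\[
A=(D+\rho^2\chi^2-z)^{-1},\qquad T=BA_0B^\dagger,
\]
where $A_0$ is $A$ for the crystal. We have $\|T(k)\|\le1+C|z|/\rho^2$, and we choose $c_0$ so that $\theta\|T(k)\|\le(1+\theta)/2<1$. Then
\begin{equation}
\label{A}
A=A_0+A_0B^\dagger V(1-TV)^{-1}BA_0,
\end{equation}
and $\rho^2A$, $\rho BA$ and $BAB^\dagger$ have norms at most $C$. The reduced operator is $K=\rho^2\chi A\chi$. For non-real $z$, the identity $G=A+\rho^2A\chi^2G$ gives
\begin{equation}
\label{Gamma}
\Gamma\equiv(1-K)^{-1}=1+\rho^2\chi G\chi,\qquad \chi G=\Gamma\chi A .
\end{equation}
Each bond acts on $K$ through a vector $f_e(z)=\rho\chi AB^\dagger|e\rangle$, with
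\begin{equation}
\label{dK}
\partial_eK=f_e(z)f_e(z^*)^\dagger,\qquad\Big\|\sum_ef_ef_e^\dagger\Big\|\le C .
\end{equation}

The central estimate says that no single bond is strongly coupled to the long waves. There is an exponent $a_1$, depending on $\Delta$, such that, for any non-random $3\times3$ Fourier multiplier $m$ and any $p\ge2$,
\begin{equation}
\label{key}
\|mf_e\|_p\le Cp^{a_1}|m|,\quad |m|^2\equiv\frac1N\sum_{|k|\le2\rho}\|m(k)\|^2 .
\end{equation}

To prove this, we split $T$ into near and far parts. Let $\jb x=1+|x|$. The $j$th derivatives of $T(k)$ are bounded by $C_j(|k|+\rho)^{-j}$. A dyadic decomposition in $|k|$ then shows that the kernel on the infinite lattice obeys $|T(x)|\le C\jb x^{-3}\jb{\rho x}^{-4}$. For $R\ge1$, put $T_1(x)=T(x)e^{-|x|^2/R^2}$ and $T_2=T-T_1$. The symbol of $T_1$ is an average of shifts of $T(k)$, so that $\theta\|T_1\|\le(1+\theta)/2$. Because $\rho L\ge1$, the factor $\jb{\rho x}^{-4}$ controls the sum over periodic images. In terms of the periodic distance, we thus have
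\begin{align}
|T_1(x)|&\le C\jb x^{-3}e^{-|x|^2/R^2},\nonumber\\
|T_2(x)|&\le C\jb x^{-1}(R+|x|)^{-2}.\label{kernels}
\end{align}

We next introduce weights, centred on a given bond $e$. If an operator $U$ has $|U_{xy}|\le C\jb{x-y}^{-3}$, and $|\gamma|\le1/4$, then (cf.\ Ref.~\cite{Stein})
\begin{equation}
\label{power}
\|\jb x^{\gamma}U\jb x^{-\gamma}-U\|\le C|\gamma| .
\end{equation}
Indeed, the kernel of the difference is at most $C|\gamma|\jb{x-y}^{-3}$ times a further factor. This factor is $|x-y|/\jb x$ if $\jb x$ and $\jb y$ differ by less than a factor of 2, and is otherwise the square root of the larger divided by the smaller. Summing against $\jb y^{-3/2}$ gives $C|\gamma|\jb x^{-3/2}$ in each region, and Schur's test yields Eq.~(\ref{power}).

Conjugating $T_1$ by $e^{\gamma|x|/R}$ changes it by a kernel bounded by $C\jb x^{-3}e^{-|x|^2/R^2}(e^{|\gamma||x|/R}-1)$. This has sum at most $C|\gamma|$, and the conjugated kernel still satisfies the hypothesis of Eq.~(\ref{power}). We can therefore fix a small $\beta>0$, independent of $R$, $\rho$ and $L$, for which the Neumann series converge and give
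\begin{align}
\|w_1^{-1}(1-T_1V)^{-1}w_1\|&\le C,& w_1&=\jb x^\beta e^{\beta|x|/R},\label{w1}\\
\|w_2^{-1}(1-VT)^{-1}w_2\|&\le C,& w_2&=\jb x^{\beta/2}.\label{w2}
\end{align}

Now let $F=\rho BA\chi m^\dagger$. Its row $F(e)$ is $(mf_e(z^*))^\dagger$, so it suffices to bound the finite quantity $\Lambda=\max_e\|F(e)\|_p$. We may assume that $p\ge8/\beta$. Define
\[
\Phi=(1-T_1V)F=\rho BA_0\chi m^\dagger+T_2VF .
\]
By Eq.~(\ref{w1}), $\|F(e)\|^2\le C\sum_{e'}w_1(e')^{-2}\|\Phi(e')\|^2$. Since $\sum w_1^{-2}\le CR^{3-2\beta}$, it follows that
\begin{equation}
\label{loop1}
\Lambda\le CR^{3/2-\beta}\max_e\|\Phi(e)\|_p .
\end{equation}
The mean of $\Phi$ is a bounded, translation-invariant operator times $\chi m^\dagger$, so Parseval's identity gives $\|\overline\Phi(e)\|\le C|m|$. Its derivatives are
\[
\partial_{e'}\Phi(e)=\langle e|T_2(1-VT)^{-1}|e'\rangle\,F(e').
\]
Equations (\ref{kernels}) and (\ref{w2}) show that the row $\langle e|T_2(1-VT)^{-1}w_2$ has norm at most $CR^{(\beta-3)/2}$. Hence
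\[
\Big(\sum_{e'}\|\partial_{e'}\Phi(e)\|^2\Big)^{1/2}\le CR^{(\beta-3)/2}\max_{e'}\frac{\|F(e')\|}{w_2(e')}.
\]
The last maximum has $p$-norm at most $(\sum w_2^{-p})^{1/p}\Lambda\le C\Lambda$. Combining Eqs.~(\ref{vec}) and (\ref{loop1}), we find that
\begin{equation}
\Lambda\le CR^{3/2}|m|+C\sqrt p\,R^{-\beta/2}\Lambda .
\end{equation}
The choice $R=(2C\sqrt p)^{2/\beta}$ absorbs the last term, and proves Eq.~(\ref{key}) with $a_1=3/(2\beta)$.

We turn to the average of the reduced operator, which plays the part of an effective crystal. Let $h(k,z)$ be the $3\times3$ symbol of $1-\overline K$. It can be defined for every real $k$ by shifting the argument of each multiplier by $k$ and taking the zero-momentum block, which amounts to twisting the boundary conditions. By Eq.~(\ref{A}), $K$ is built from $V$, $(1-TV)^{-1}$, and the multipliers $\rho^2\chi A_0\chi$, $\rho BA_0\chi$ and $\rho\chi A_0B^\dagger$. Thus $h$ is a smooth function of $\xi=k/\rho$ and $z/\rho^2$, with derivatives bounded uniformly in $\rho$ and $L$.

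For any twist, $D$ lies between $D_\pm=(1\pm\theta)D_0$. Inversion reverses operator inequalities, so for real $z$
\begin{equation}
\label{sandwich}
\frac{D_--z}{D_-+\rho^2\chi^2-z}\le h\le\frac{D_+-z}{D_++\rho^2\chi^2-z}.
\end{equation}
In particular, $h(0,z)=-z/(\rho^2-z)$, and $h(k,0)\asymp|\xi|^2$ for $|\xi|\le1$. The Taylor expansion of $h(k,0)$ therefore begins with a positive-definite quadratic form.

From now on we take
\begin{gather}
\rho=M\omega,\qquad z=(\omega+i/t)^2,\qquad M/\omega\le t\le L,\nonumber\\
\eta=\mathrm{Im}\,z/\rho^2,\qquad H(k)=h(k,\omega^2).\label{param}
\end{gather}
The constants in this paragraph and the next do not depend on $M$. By Eq.~(\ref{sandwich}), $H\le-c/M^2$ for $|k|\le c_1\omega$, and $H\ge c/M^2$ for $|k|\ge C_1\omega$. In the annulus between these radii, Taylor's theorem gives
\begin{equation}
\label{mono}
\partial H/\partial|\xi|\ge c|\xi|-C(|\xi|^2+M^{-2})\ge c/M,
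\end{equation}
provided that $M$ is large. Each ordered eigenvalue of $H$ therefore passes through zero exactly once on each ray from the origin. Degeneracies between the branches cause no difficulty, since Eq.~(\ref{mono}) is a matrix inequality.

Taylor's theorem also gives $h(k,z)-H=-i\eta[1+O(1/M)]$ for $|k|\le C_1\omega$. For other $k$ the difference is $O(\eta)$, and $\eta\le2/M^3$. Define
\[
Y=(|H|+\eta)^{-1/2},\qquad\Gamma_0=h(k,z)^{-1}.
\]
Then $\|Y(h-H+i\eta)Y\|\le C/M$ for all $k$, while $Y(H-i\eta)Y$ has an inverse of norm at most $\sqrt2$. For large $M$, we conclude that
\begin{equation}
\label{G0}
\|Y^{-1}\Gamma_0Y^{-1}\|\le2 .
\end{equation}
We fix $M$ large enough for these estimates and for Eq.~(\ref{remove}) below. Then $\rho\asymp\omega$, $\rho\eta\asymp1/t$ and $\rho^3/\eta\asymp\omega^4t$.

It remains to count the nearly resonant wavevectors. Let $\mu(k)$ be the smallest modulus of an eigenvalue of $H(k)$. By Eq.~(\ref{mono}), for small $\delta$ the set $\{\mu\le\delta\}$ lies in the annulus, and meets each ray in a total length $\asymp\rho\delta$. A ball $\mathcal B$ of radius $s$ meets the annulus within a solid angle $C(s/\rho)^2$. Moreover, $\mu$ changes by at most $C/(\rho L)\le C\eta$ between neighbouring allowed wavevectors, so volumes may be converted into numbers of points. For $1/L\le s\le2\rho$ and $\delta\ge\eta$, we obtain
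\begin{align}
\#\{k\in\mathcal B:\mu\le\delta\}&\le CNs^2\rho\delta,\nonumber\\
\#\{k:\mu\le C\eta\}&\ge cN\rho^3\eta .\label{count}
\end{align}
(The first bound is trivial if $\delta$ is not small.) Since $\|Y(k)\|^2=1/(\mu+\eta)$, summing over dyadic values of $\delta$ gives
\begin{equation}
\label{Ysum}
\frac1N\sum_{k\in\mathcal B}\|Y(k)\|^2\le Cs^2\rho\ln L,\qquad|Y^2|^2\le\frac{C\rho^3}\eta .
\end{equation}
In particular, $|Y|^2\le C\rho^3\ln L$.

We can now show that the fluctuation $\delta K=K-\overline K$ is a small perturbation. Apply Eq.~(\ref{mat}) to $YKY$, with $p=100\ln L$. By Eq.~(\ref{dK}), $\Sigma\le C\eta^{-1}\max\|Yf_e\|^2$, where the maximum runs over the bonds and over $z$ and $z^*$. Taking this maximum costs a factor $(12N)^{1/p}\le C$ in the $p$-norm. Equations (\ref{key}) and (\ref{Ysum}) then give
\[
\|Y\delta KY\|_p\le C(\rho^3/\eta)^{1/2}(\ln L)^{a_1+1}.
\]
By Markov's inequality, for $L\ge L_0$ and outside an event of probability $L^{-100}$,
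\begin{equation}
\label{small}
\|Y\delta KY\|\le\varepsilon\equiv(\omega^4t)^{1/2}(\ln L)^{a_2},
\end{equation}
where $a_2=a_1+2$. If $\varepsilon\le1/4$, Eqs.~(\ref{G0}) and (\ref{small}) imply that
\begin{equation}
\label{main}
\|Y^{-1}\Gamma Y^{-1}\|\le4,\qquad\|Y^{-1}(\Gamma-\Gamma_0)Y^{-1}\|\le8\varepsilon .
\end{equation}
On the exceptional event, we still have $\|\Gamma\|\le1+1/\eta\le CL$ by Eq.~(\ref{Gamma}). Since $\varepsilon\ge L^{-3/2}$, this event has a negligible effect on the mean, and
\begin{equation}
\label{mean}
\overline\Gamma(k)=\Gamma_0(k)+O(\varepsilon\|Y(k)\|^2).
\end{equation}

Having controlled the resolvent, we can prove (I). Fix $\omega\in[1/L,1]$, and consider any vector with $\|u\|\le1$ and $\|(D-\omega^2)u\|\le2\omega^5$. Choose
\[
t=\min\{L,\ \omega^{-4}(\ln L)^{-2a_2}/16\},
\]
so that $\varepsilon\le1/4$. If $t<M/\omega$, the right-hand side of Eq.~(\ref{resI}) exceeds 1 for $a\ge2a_2+1$, and there is nothing to prove. Otherwise $\rho$ is small and Eq.~(\ref{main}) applies. We have $\|(D-z)u\|\le C\rho^2\eta$, and $\chi u=\Gamma\chi A(D-z)u$ by Eq.~(\ref{Gamma}). Hence
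\begin{equation}
\label{shell}
\|Y^{-1}\chi u\|\le4\|Y\|\,C\eta\le C\sqrt\eta .
\end{equation}
This says that the mode is concentrated on thin shells in $k$-space, which forces it to spread in real space.

To make this quantitative, take a function $W\ge0$ with $W\ge1$ on the box $Q$, whose Fourier transform is bounded by $CL_b^3$ and vanishes for $|k|>1/L_b$. For any normalized $\phi$,
\begin{align*}
\langle\phi|YWY|\phi\rangle&\le\frac{CL_b^3}N\sum_{|k-k'|\le1/L_b}|\phi_k|^2\|Y(k')\|^2\\
&\le C\rho L_b\ln L,
\end{align*}
by the Cauchy-Schwarz inequality and Eq.~(\ref{Ysum}). With Eq.~(\ref{shell}), this shows that $\chi u$ has weight at most $C(L_b/t)\ln L$ in every box of size $L_b$.

The filter $\chi$ must still be removed. Let $w=(1+|x|/L_b)^{-2}$, centred on $Q$. The constants leading to Eq.~(\ref{remove}) do not depend on $M$. The difference between $\langle wu|D|wu\rangle$ and $\mathrm{Re}\langle w^2u|D|u\rangle$ is
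\[
\sum_e\kappa_e(w_x-w_{x+r_e})^2\,\mathrm{Re}\,[(r_e\cdot u_x)^*(r_e\cdot u_{x+r_e})].
\]
As $L_b\ge1/\omega$, it follows that $\langle wu|D|wu\rangle\le C\omega^2(\|wu\|+\omega^3)^2$. Equation (\ref{stable}) gives $\rho^2(1-\chi)^2\le CD$. Also, $\|\chi-w\chi w^{-1}\|\le C/(\rho L_b)\le C/M$, because the kernel of $\chi$ decays rapidly beyond $1/\rho$. Writing
\[
wu=(1-\chi)wu+(\chi-w\chi w^{-1})wu+w\chi u,
\]
we obtain
\begin{equation}
\label{remove}
\|wu\|\le(C/M)(\|wu\|+\omega^3)+\|w\chi u\| .
\end{equation}
For large $M$, the term in $\|wu\|$ on the right is absorbed. Summing $\|w\chi u\|^2$ over boxes, and using $\omega^6\le L_b/t$, we arrive at $P(L_b)\le C(L_b/t)\ln L$. This is Eq.~(\ref{resI}), for any $a\ge2a_2+2$.

To cover all frequencies at once, we apply this argument on a grid of spacing $L^{-5}$. The total failure probability is below $L^{-10}$. Any $u$ with $\|u\|\le1$ and $\|(D-\omega^2)u\|\le\omega^5$ satisfies our hypothesis at the next grid point above $\omega$, and so obeys Eq.~(\ref{resI}). The bound is trivial for $\omega>1$.

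For the infinite lattice, we build periodic samples with $L=2^n$ from the force constants around the origin. By the Borel-Cantelli lemma, almost surely the bound just proved holds for all large $n$. Given an eigenmode of small frequency, choose $\omega^{-6}\le L<2\omega^{-6}$, and cut the mode off smoothly at a distance $cL$. The result satisfies $\|(D-\omega^2)u\|\le C/L\le\omega^5$ on the periodic sample. Equation (\ref{resI}) then gives the second part of (I), after an increase in $a$.

One consequence concerns finite models of the kind studied in Ref.~\cite{Ludlam}. Since $D_-\le D\le D_+$, there are at least $cN^{3/4}$ modes with $4(\ln L)^a/L\le\omega\le L^{-1/4}$. By (I), with high probability none of them has more than half of its weight in a box of size $L/[4(\ln L)^a]$.

We next prove (II), taking $C_0$ large and $a\ge4a_2+2$, so that both $\eta$ and $\varepsilon$ are small. By Eq.~(\ref{Gamma}),
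\[
\rho^4I_{\rm coh}=\frac{\|\overline\Gamma-1\|_\HS^2}N,\qquad\rho^4I_{\rm sc}=\frac{\E\|\Gamma-\overline\Gamma\|_\HS^2}N .
\]
Call a wavevector resonant if it belongs to the second set in Eq.~(\ref{count}). Each resonant $k$ lies in the annulus, and has a unit vector $v_k$ for which $h(k,z)v_k$ and $h(k,z)^\dagger v_k$ are $O(\eta)$. Thus $\|\Gamma_0(k)\|\ge c/\eta$ there. Equations (\ref{G0})--(\ref{Ysum}) and (\ref{mean}) now give $\rho^4I_{\rm coh}\asymp\rho^3/\eta$. It remains to show that $\rho^4I_{\rm sc}\asymp(\rho^3/\eta)^2$.

We expand $\Gamma=\Gamma_0+\Gamma_0\delta K\Gamma_0+\mathcal R$, where $\mathcal R=\Gamma_0\delta K\Gamma\delta K\Gamma_0$ involves only wavevectors $|k|\le2\rho$. When Eq.~(\ref{small}) holds, $\|Y^{-1}\mathcal RY^{-1}\|\le16\varepsilon^2$, and so
\[
N^{-1}\|\mathcal R\|_\HS^2\le C\varepsilon^4\eta^{-1}|Y|^2\le C(\omega^4t)^3(\ln L)^{4a_2+1}.
\]
Otherwise $\|\mathcal R\|\le CL^2$, which adds $O(L^{-96})$ to the mean. Both contributions are negligible beside $(\omega^4t)^2$. We need therefore consider only
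\[
I_1=N^{-1}\E\|\Gamma_0\delta K\Gamma_0\|_\HS^2 .
\]
Equations (\ref{vec}), (\ref{dK}) and (\ref{key}), the last with $p=4$, give the upper bound $I_1\le C|\Gamma_0|^4\le C(\rho^3/\eta)^2$.

For the lower bound, we project $K$ onto the orthonormal variables $g_e$, and use $\E[g_eK]=\E[V'(g_e)\partial_eK]$. Bessel's inequality and translation invariance give
\begin{gather}
I_1\ge\frac1{6N^2}\sum_{k,k'}\|\Gamma_0(k)S(k,k')\Gamma_0(k')\|^2,\label{bessel}\\
S(k,k')={\sum_e}'\,\E\big[V'(g_e)\,\hat f_e(k;z)\hat f_e(k';z^*)^\dagger\big].\nonumber
\end{gather}
Here $\hat f_e(k)=\sum_xe^{-ik\cdot x}f_e(x)$, and the primed sum is over the six bonds at the origin.

The matrix $S$ varies slowly. By translation invariance, $\sum'\E|\hat f_e(k;z)-\hat f_e(k';z')|^2$ is at most three times the mean squared norm of the difference between the corresponding shifted versions of the operator $\rho\chi AB^\dagger$. By Eq.~(\ref{A}), this norm is $O(|k-k'|/\rho+|z-z'|/\rho^2)$. Hence
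\[
S(k,k')=S_0(k)+O(|k-k'|/\rho+\eta),
\]
where $S_0(k)$ is $S(k,k)$ evaluated at $z=\omega^2$.

This last matrix is positive definite. Changing $V_e$ is a rank-one perturbation, and it multiplies $f_e$ by a scalar. Both this scalar and its inverse are bounded, since $\|BAB^\dagger\|\le C$ for all configurations. The factor $V'(g_e)$ can therefore be dropped, at the cost of a constant. What is left is the symbol of $\rho^2\chi\,\E[AD_0A]\chi$, and $\E[AD_0A]\ge\overline AD_0\overline A$. In the annulus, $\chi=1$ and $\rho^2\overline A=1-H\ge1/2$, so that $S_0(k)\ge c$.

We now divide the resonant wavevectors into a bounded number of classes, in each of which $k/\rho$ and $v_k$ vary by less than a small constant. One class contains at least $cN\rho^3\eta$ points. For any two of these, $|v_k^\dagger S(k,k')v_{k'}|\ge c$, and therefore $\|\Gamma_0(k)S(k,k')\Gamma_0(k')\|\ge c/\eta^2$. Equation (\ref{bessel}) gives $I_1\ge c(\rho^3/\eta)^2$, which completes the proof of (II).

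Finally, we prove (III), by estimating the second moment
\[
\mathcal M(z)=\sum_x|x|^2\,\E\|G_{x0}\|_\HS^2
\]
of the infinite lattice in two ways. Let $t$ be large, and let
\[
\omega_1\le\omega\le2\omega_1,\qquad\omega_1=t^{-1/4}(\ln t)^{-a_2}.
\]
We compare with a periodic sample of size $L=\lceil\omega^{-20}\rceil$, for which $\varepsilon$ and $\eta$ both tend to zero as $t\to\infty$.

On either lattice, the Combes-Thomas bound \cite{AW} states that $\|G_{xy}\|\le(C/\mathrm{Im}\,z)e^{-c|x-y|\,\mathrm{Im}\,z}$. Since $\mathrm{Im}\,z\ge\omega^5$, the two averaged symbols $\overline G(k)$ differ by an exponentially small amount at the allowed wavevectors. The infinite-lattice symbol and $\Gamma_0$ have $k$-derivatives of at most $C\omega^{-10}$, so they change negligibly between these points. Equations (\ref{Gamma}) and (\ref{mean}) thus give, for the infinite lattice,
\[
\rho^2\overline G(k)=\Gamma_0(k)+o(1/\eta),\qquad|k|\le C_1\omega .
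\]

Each ray contains a point of the annulus where $\mu=0$, and there $\|\Gamma_0\|\ge1/(2\eta)$. Within a distance $C\rho\eta$, it contains another where $\mu\ge7\eta$, and there $\|\Gamma_0\|\le1/(4\eta)$ by Eq.~(\ref{G0}). The integral of $\|\nabla\overline G\|^2$ along this segment is at least $c/(\rho^5\eta^3)$. Using Jensen's inequality and Parseval's identity, and integrating over directions, we find that
\begin{equation}
\label{Mlow}
\mathcal M\ge c\int\|\nabla\overline G(k)\|^2d^3k\ge\frac c{(\rho\eta)^3}\ge ct^3 .
\end{equation}

To relate $\mathcal M$ to the conductivity, we use a normal-mode representation of the current, similar to that of Ref.~\cite{Allen}. Let $X$ and $X_b$ be one Cartesian component of the positions of the sites and of the bond midpoints. The corresponding component of Eq.~(\ref{current}) is $\langle\dot u|Z|u\rangle$, where
\[
Z=(X_bB-BX)^\dagger\kappa B,\qquad Z-Z^\dagger=[D,X].
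\]
Put $\Omega=D^{1/2}$, with spectral projections $\Pi(d\nu)$. The operator $Z\Omega^{-1}$ is real and bounded, because $\|Bu\|\le C\|\Omega u\|$. Let $Z_+$ and $Z_-$ be its symmetric and antisymmetric parts. In terms of the trace per atom, $\tau(O)=\E\,\mathrm{tr}\,O_{00}$, we define the positive measures
\[
n_\pm(d\nu,d\nu')=\sum\tau[Z_\pm^\dagger\Pi(d\nu)Z_\pm\Pi(d\nu')],
\]
where the sum is over the three components. Their total masses are at most $C$.

In the Gibbs state, $\dot u$ and $\Omega u$ are independent white noises, which the dynamics rotates into each other at the rate $\Omega$. Wick's theorem gives $\mathcal C(t')=\sum_\pm\int\cos[(\nu\pm\nu')t']\,dn_\pm$. Both terms contribute positively to $\sigma$, so that
\begin{equation}
\label{GK}
\sigma(t)\ge\int\frac{t\,dn_-}{1+t^2(\nu-\nu')^2}.
\end{equation}
On the other hand, $\mathcal M=\sum\tau([X,G]^\dagger[X,G])$, with $[X,G]=G[D,X]G$ and
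\[
[D,X]=(Z_-\Omega+\Omega Z_-)+(Z_+\Omega-\Omega Z_+).
\]
It follows that
\[
\mathcal M\le2\int\frac{(\nu+\nu')^2dn_-+(\nu-\nu')^2dn_+}{|\nu^2-z|^2\,|\nu'^2-z|^2}.
\]
Now $|\nu^2-z|\ge(\nu+\omega)|\nu-\omega-i/t|$, and $\nu+\nu'\le(\nu+\omega)(\nu'+\omega)/\omega$. The product of the two remaining Lorentzians has integral $2\pi t^3/[4+t^2(\nu-\nu')^2]$ over all real $\omega$. Integrating from $\omega_1$ to $2\omega_1$, and using Eqs.~(\ref{Mlow}) and (\ref{GK}), we obtain
\[
c\,\omega_1t^3\le Ct^2\omega_1^{-2}\sigma(t)+Ct\,\omega_1^{-4}.
\]
Thus $\sigma(t)\ge c\,\omega_1^3t-C/(t\omega_1^2)$. The last term tends to zero, and Eq.~(\ref{resIII}) follows for $a\ge3a_2+1$.

In summary, for every $\Delta<2$ the long waves of the force-constant-disordered f.c.c. lattice are scattered at a rate of order $\omega^4$. No low-frequency mode can be localized within less than the corresponding mean free path, up to a logarithm, and the thermal conductivity diverges with at least the exponent predicted by kinetic theory. The absence of a vibrational insulator, suggested by the phase diagram of Ref.~\cite{Ludlam}, is therefore a theorem for this model. Our bounds do not show that the localization length is infinite at any fixed $\omega>0$, although this is expected, and they do not address the position of the mobility edge or the multifractal spectrum there. These questions remain open to rigorous treatment, as does the limiting case $\Delta=2$.

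\end{document}
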